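\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\no}[1]{\medskip\noindent\textbf{#1.}\ }
\newenvironment{stat}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\smallskip}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\N}{\mathbf N}
\newcommand{\F}{\mathbf F}\newcommand{\kk}{\mathbf k}\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}\newcommand{\cP}{\mathcal P}
\newcommand{\z}{\zeta}
\newcommand{\RHom}{\operatorname{RHom}}
\title{On the range of validity of a character formula for tilting modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\no{1}
Fix an irreducible root system with Coxeter number $h$, and let $G$ be the
corresponding simply connected group over an algebraically closed field $\kk$
of characteristic $p$. We use the notation of Lusztig and Williamson
\cite{LW}. Thus $X^+$ is the set of dominant weights and $X^{++}=X^++\rho$.
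For $\z\in X^{++}$ there are three characters of highest weight $\z-\rho$: the
Weyl character $S^0_\z$, the character $S_\z$ of the indecomposable tilting
$G$-module, and its analogue $S^1_\z$ for the quantum group at a $p$-th root
of unity. The coefficients in $S^1_\z=\sum_\mu x_{\mu,\z}S^0_\mu$ are values
of parabolic Kazhdan--Lusztig polynomials \cite{S1,S2}. Put
$|\z|=\max_\alpha\check\alpha(\z)$, the maximum being over all roots.

Let $\z=\z^0+p\z^1+\dots+p^{k-1}\z^{k-1}+p^k\eta$, with $k\ge0$, the $\z^j$
restricted and $\eta\in X^{++}$. The main result of \cite{LW} is the formula
\[
S_\z=\sum_{\mu_0,\dots,\mu_k\in X^{++}}x_{\mu_k,\eta}\,
x_{\mu_{k-1},\z^{k-1}+p\mu_k}\cdots x_{\mu_0,\z^0+p\mu_1}\,S^0_{\mu_0}.
\tag{a}
\]
It is proved there for $p\gg0$ and $\eta$ restricted, assuming the case $k=0$.
That assumption now follows from the character formula of \cite{RW,AMRW},
which gives (a) for $|\eta|\le Np$ when $N$ is fixed and $p$ is large in terms
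of $N$. Estimates of the kind given by Fiebig \cite{Fi} require $p$ to be
doubly exponential in $N$.

Andersen's conjecture \cite{A2} would give (a) for $|\eta|<p^2$. Williamson's
counterexamples \cite{W} leave open the case of a fixed group and large $p$
(see \cite{LW2}). Elias and Hazi \cite{EH} report that Speyer and Williamson
have announced counterexamples of a different kind, with no arithmetic
component. I have not seen that work, and I claim no priority for the failure
of the conjecture.

We prove the following.
\begin{itemize}
\item For each root system there is $\epsilon>0$ such that (a) holds whenever
$|\eta|\le p^{1+\epsilon}$, for all but $O(\sqrt x)$ of the primes $p\le x$.
For every large $p$ it holds whenever $|\eta|\le p(\log p)^\epsilon$
(Corollary 8).
\item The exponent $\epsilon$ cannot be independent of the group. For
$G=SL_{48d+42}$ and \emph{every} large $p$, (a) fails for some $\eta$ with
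$|\eta|=O(p^{1+1/(2d-1)})$ (Corollary 16).
\item Every polynomial with coefficients in $\N$ governs some tilting
multiplicity for a fixed $SL_n$: the multiplicity is $0$ or $1$ according as
the polynomial does or does not vanish modulo $p$ at a point determined by the
highest weight (Theorem 15).
\end{itemize}
The proof of the first statement (nos.~4--8) makes effective the change of
scalars on the Springer resolution used by Achar, Hardesty and Riche
\cite{AHR}. The other two (nos.~9--16) adapt Williamson's idea \cite{W} of
realizing a prescribed product of roots as an intersection form. The new
ingredient there is a family of $GL_3$-modules which inserts a variable into
that product.

\no{2. Notation}
Let ${}^fW$ be the set of elements $x$ of the affine Weyl group for which
$x\cdot0$ is dominant, and let $\ell$ be the length. Let $n_{y,x}$ be the
antispherical Kazhdan--Lusztig polynomials, so that
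$x_{y\cdot0+\rho,\,x\cdot0+\rho}=n_{y,x}(1)$ for large $p$. For a character
$\xi$, its $j$-th Frobenius twist is $\xi^{(j)}$. In nos.~4--8 all implied
constants depend only on the root system.

\no{3}
For large $p$ we have $S_{\nu+p\rho}=S^1_{\nu+p\rho}$ for all restricted $\nu$
(see \cite[6(a)]{LW}, or Theorem 7 below). Put
$\Pi=\prod_{j<k}S_{\z^j+p\rho}^{(j)}$. Donkin's tensor product formula
\cite{Do} gives $S_\z=\Pi\,S_\eta^{(k)}$. Its quantum analogue \cite{A1} reads
$S^1_{\nu+p\mu}=S^1_{\nu+p\rho}(S^0_\mu)^{(1)}$. Using it to sum over
$\mu_0,\mu_1,\dots$ in turn, as in \cite{LW}, we find that the right side of
1(a) is $\Pi\,(S^1_\eta)^{(k)}$. The character ring is a domain. So for large
$p$,
\[
\text{1(a) holds if and only if }S_\eta=S^1_\eta. \tag{a}
\]

\no{4}
Let $\Lambda=\Z[1/M]$, where $M$ depends only on the root system and will be
enlarged finitely many times. Let $\widetilde{\mathcal N}\to\mathcal N$ be the
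Springer resolution over $\Lambda$. For a field $K$ over $\Lambda$, let
$\mathcal D_K$ be the bounded derived category of
$G\times\mathbb G_m$-equivariant coherent sheaves on
$\widetilde{\mathcal N}_K$. Let $\langle1\rangle$ be the shift of grading and
$\{1\}=\langle1\rangle[1]$. We take classes in the Grothendieck group modulo
$[Y\{1\}]=[Y]$. We need four known facts.

(a) (\cite{B1}, \cite[\S3]{AHR}.) There are exotic standard and costandard
objects $\Delta_x,\nabla_x$ for $x\in{}^fW$, with $\Delta_1=\nabla_1=\cO$, and
a wall-crossing functor $\Psi_s$ for each simple reflection $s$. They are
defined over $\Lambda$ and commute with change of scalars. The class
$[\Psi_s\Delta_x]$ is $[\Delta_x]+[\Delta_{xs}]$ if $xs\in{}^fW$, and $0$
otherwise. Up to a bounded shift of grading, each of $\Delta_x,\nabla_x$ has
the form $J(\cO(\pm\mu))$, where $\mu\in X^+$, $|\mu|=O(\ell(x))$, and $J$
belongs to a fixed finite set of braid group functors. The $\Psi_s$ and the
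$J$ are given by kernels supported on
$\widetilde{\mathcal N}\times_{\mathcal N}\widetilde{\mathcal N}$.

(b) (\cite{B1,AHR}.) In characteristic $0$, the objects $\Delta_x,\nabla_x$
lie in the heart of the exotic t-structure. The image $L_x$ of a nonzero
morphism $\Delta_x\to\nabla_x$ has class $\sum_yn_{y,x}(1)[\Delta_y]$. If
$x<xs$ in ${}^fW$, then $\Psi_sL_x$ is a direct sum of objects $L_y\{j\}$,
with $y=xs$ exactly once and $y<xs$ otherwise.

(c) (\cite{AR}, \cite[\S9]{AHR}.) For $p>h$ there is a triangulated functor
$\Phi:\mathcal D_\kk\to D^b\operatorname{Rep}G$ with $\Phi\{1\}\cong\Phi$. It
takes $\Delta_x$ to the Weyl module of highest weight $x\cdot0$, and each
$\Psi_{s_r}\cdots\Psi_{s_1}\cO$ to a tilting module.

(d) (\cite[\S\S1.5, 6.2]{BM}, \cite{B2}.) There is an equivariant tilting
generator $\cE$ on $\widetilde{\mathcal N}$ over $\Lambda$, which is a vector
bundle, with the following properties. The graded algebra
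$A=\operatorname{End}(\cE)^{\mathrm{op}}$ is finite over the polynomial ring
$S=\cO(\mathfrak g^*)$, and $A_\Q$ has finite global dimension. The functor
$\RHom(\cE,-)$ identifies $\mathcal D_K$ with the bounded derived category of
finitely generated graded $G$-equivariant $A_K$-modules. In characteristic $0$
it takes the exotic t-structure to the perverse coherent t-structure
$(\cP^{\le0},\cP^{\ge0})$ of middle perversity.

To describe the latter, let $\mathcal N_i\subset\mathcal N$ be the union of
the orbits of codimension at least $2i$. The functor $\DD=\RHom_A(-,A)$
exchanges left and right modules and lifts Grothendieck duality on the
Gorenstein variety $\mathcal N$. Then $Y\in\cP^{\le0}$ if and only if $H^i(Y)$
is supported on $\mathcal N_i$ for all $i$, and $Y\in\cP^{\ge0}$ if and only
if $\DD Y\in\cP^{\le0}$.

\no{5}
Under 4(d), each $\Psi_s$ or $J$ is the tensor product with a bounded complex
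of bimodules. Its cohomology is supported on the diagonal of
$\mathfrak g^*\times\mathfrak g^*$. By the Artin--Rees lemma we may take its
terms to be supported there too, and hence finite over $S$ on the left. These
terms and $A$ form a finite list of \emph{basic} modules.

After enlarging $M$, each basic module has a presentation over $S$ by weight
vectors whose relations form a monic Gr\"obner basis. We use the standard
monomials as a $\Lambda$-basis. The part of degree at most $d$ has rank
$d^{O(1)}$, and the division algorithm in it takes $d^{O(1)}$ steps. Hence the
Chevalley generators, and the basis elements of $A$ of degree at most $d$, act
on that part by matrices whose entries have $d^{O(1)}$ digits.

Now we work over $\Q$, with data depending on an integer $N\ge2$. A matrix is
\emph{tame} if it can be written with $N^{O(1)}$ digits. A graded
representation $V$ of $G$ is tame if it has a basis of homogeneous weight
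vectors, with degrees of absolute value $N^{O(1)}$, in which the Chevalley
generators have tame matrices. A tame module is the cokernel of a graded
equivariant map $A\otimes V'\to A\otimes V$ given by a tame matrix, with
$V,V'$ tame. A tame map of modules is one given on generators by a tame
matrix. A tame projective is the image of a tame idempotent on such an
$A\otimes V$. Finally, an object of $\mathcal D_\Q$ is tame if it is
represented by a complex of tame projectives and tame maps in a bounded range
of cohomological degrees.

By Cramer's rule, a consistent tame linear system over $\Q$ has a tame
solution, and the kernel of a tame matrix has a tame basis. We also use
Hermann's bound (see \cite[\S3]{As}): the solutions of $r$ homogeneous linear
equations over $\Q[z_1,\dots,z_e]$, with coefficients of degree at most $d$,
are generated by solutions of degree at most $(2rd)^{2^e}$.

Here $e=\dim\mathfrak g$ is fixed. So the kernel of a tame map
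$A\otimes V'\to A\otimes V$ is generated in degrees at most $N^{O(1)}$. The
sum of its components in these degrees is a tame representation, so the kernel
is the image of a tame map. It follows that kernels and cokernels of tame maps
of tame modules are tame. Liftings and splittings, when they exist, are
solutions of tame linear systems.

Since $A_\Q$ has finite global dimension and $G_\Q$ is linearly reductive, a
complex of bounded length is resolved by projectives in a bounded number of
such steps. Therefore:

(a) \emph{Cones, the ordinary truncations $\tau^{\le c},\tau^{\ge c}$ with
their canonical morphisms, and the functors $\DD,\Psi_s,J$ preserve tameness.
The chain maps between two tame complexes have a tame basis.}

The same holds for right modules. Each use of (a) increases the exponent in
$N^{O(1)}$, so we may use it only a bounded number of times. In particular we
cannot construct $L_x$ by induction on $\ell(x)$.

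\begin{stat}{Lemma 6}
The objects $L_x$ with $\ell(x)=O(N)$ are tame.
\end{stat}

We begin with line bundles. Let $\omega_i$ be the fundamental weights,
$V_i=H^0(G/B,\cO(\omega_i))$, and $S'=\operatorname{Sym}(\bigoplus V_i)$,
graded by $X^+$. The total space of $\bigoplus\cO(-\omega_i)$ over
$\widetilde{\mathcal N}$ is proper over $\operatorname{Spec}(S\otimes S')$.
Hence $\bigoplus_{\mu\in X^+}\RHom(\cE,\cO(\mu))$ is represented by one fixed
bounded complex of finitely generated projective graded equivariant
$A\otimes S'$-modules. In the monomial basis of $S'$, its component of degree
$\mu$ is tame for $|\mu|=O(N)$. So $\cO(\mu)$ is tame.

The same argument applies to the complex of right modules
$\DD\cO(-\mu)=R\Gamma(\cE\otimes\cO(\mu))$, so $\cO(-\mu)$ is tame. By 4(a)
and 5(a), the objects $\Delta_x,\nabla_x$ and a nonzero morphism between them
are tame.

Next we show that the perverse truncation $Y\to\tau_\cP^{\ge1}Y$ of a tame
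object is tame. We use a variant of the construction in \cite{AB} which needs
no infinitesimal neighbourhoods. Say that $Y$ is $c$-good if $H^i(\DD Y)$ is
supported on $\mathcal N_{\min(i+1,c)}$ for all $i$. Every object is $0$-good.
For $2c>\dim\mathcal N$, the $c$-good objects are those of $\cP^{\ge1}$.

Suppose that $Y$ is $c$-good, and put
\[
Y'=\tau^{\ge c}\DD Y,\qquad Q=\tau^{\le c}\DD Y',\qquad
Y_1=\operatorname{cone}(Q\to\DD Y'\to Y).
\]
Then $Y'$ and $Q$ are supported on $\mathcal N_c$, so $Q\in\cP^{\le0}$. At the
generic point of an orbit of codimension $2c$, the cohomology of $Y'$ has
finite length over a Gorenstein local ring of dimension $2c$. There $\DD Y'$
lies in degrees at most $2c-c=c$. Thus outside $\mathcal N_{c+1}$ we have
$Q=\DD Y'$ and $\DD Y_1=\tau^{<c}\DD Y$. So $Y_1$ is $(c+1)$-good.

After a bounded number of steps we obtain a morphism from $Y$ to an object of
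$\cP^{\ge1}$ whose fibre is in $\cP^{\le0}$. This is the perverse truncation,
and it is tame by 5(a).

Finally, let $C$ be the cone of $\Delta_x\to\nabla_x$. Then $L_x$ is the fibre
of $\nabla_x\to\tau_\cP^{\ge0}C$. The lemma follows.

\begin{stat}{Theorem 7}
There is a constant $C$, depending only on the root system, with the following
property. For each $N\ge2$ there is a positive integer $D_N$ with
$\log D_N\le N^C$ such that $S_\eta=S^1_\eta$ whenever $p\nmid D_N$,
$\eta\in X^{++}$ and $|\eta|\le Np$.
\end{stat}

Such an $\eta$ lies in the lower closure of the alcove of some $x\in{}^fW$
with $\ell(x)=O(N)$. The characters $S_\eta$ and $S^1_\eta$ are obtained from
those for $x\cdot0+\rho$ by the same translation rule
(\cite[II.E.11]{Ja}, \cite[\S7]{S1}). So we may assume $\eta=x\cdot0+\rho$.

Represent each of these $N^{O(1)}$ objects $L_x$ by a tame complex. For
$L_1=\cO$ use a fixed complex which represents $\cO$ over $\Lambda$. For each
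pair $x<xs$ in our range, we claim that there is a tame quasi-isomorphism
\[
\phi_{x,s}:\textstyle\bigoplus L_y\{j\}\longrightarrow\Psi_sL_x \tag{a}
\]
realizing 4(b). The cohomology of $\Psi_sL_x\otimes^L_S\Q$ has dimension and
degrees $N^{O(1)}$. This bounds the number of summands and their shifts. A
chain map as in (a) is a quasi-isomorphism exactly when it is bijective on
that cohomology. In a tame basis of the space of chain maps, this is the
nonvanishing of a nonzero polynomial of degree $N^{O(1)}$. That polynomial is
nonzero at some point with integer coordinates of size $N^{O(1)}$, which
proves the claim.

The terms of the cone $Y$ of $\phi_{x,s}$ are direct summands of sums of
modules $B\otimes V$, with $B$ basic and $V$ tame. Fix finite graded free
resolutions of the basic modules over $S$, enlarging $M$ if necessary. They
give $d_0=N^{O(1)}$ such that, over any field $K$, all the
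$\operatorname{Tor}^S(B\otimes V,K)$ lie in degrees at most $d_0$.

Let $D_N$ be the product of:
\begin{itemize}
\item $M$, and the factorial of the largest $\dim V$ that occurs;
\item all denominators in the complexes $L_x$ and the maps $\phi_{x,s}$;
\item for each differential of each cone $Y$, in each degree at most $d_0$,
the numerator of one nonzero minor of the largest possible size.
\end{itemize}
Then $\log D_N=N^{O(1)}$.

Let $p\nmid D_N$. The divided powers of the Chevalley generators preserve the
$\Z[1/D_N]$-span of the basis of each $V$. So our complexes reduce to objects
$L_{x,\kk}$ of $\mathcal D_\kk$. Each cone $Y_\kk$ is exact in degrees at most
$d_0$, because the ranks of its differentials are unchanged there. The Koszul
complex shows that $Y_\kk\otimes^L_S\kk$ is exact in these degrees too. It is
exact in higher degrees by the choice of $d_0$. By the graded Nakayama lemma
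$Y_\kk$ is exact. Thus (a) remains a quasi-isomorphism over $\kk$.

By induction on $\ell(x)$ it follows that $L_{x,\kk}$ is a summand of some
$\Psi_{s_r}\cdots\Psi_{s_1}\cO\{j\}$. By 4(a),(b) its class is
$\sum_yn_{y,x}(1)[\Delta_y]$. By 4(c), $\Phi(L_{x,\kk})$ is a tilting module
with character $S^1_\eta$. So $S^1_\eta-S_\eta$ has nonnegative coefficients.
On the other hand $S_\eta$ is a sum of quantum tilting characters, one of
which is $S^1_\eta$ (see \cite[no.~9]{LW}). Hence $S_\eta=S^1_\eta$.

\begin{stat}{Corollary 8}
There is $\epsilon>0$, depending only on the root system, with the following
properties.

{\rm(a)} For all but $O(\sqrt x)$ of the primes $p\le x$, formula {\rm1(a)}
holds for all $k$ and all $\z$ with $|\eta|\le p^{1+\epsilon}$.

{\rm(b)} For every large $p$, it holds for all $k$ and all $\z$ with
$|\eta|\le p(\log p)^\epsilon$.
\end{stat}

Take $\epsilon=1/(2C)$ and use 3(a). For (a), take
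$N=\lceil x^\epsilon\rceil$; then $D_N$ has $O(\sqrt x)$ prime factors. For
(b), take $N=\lceil(\log p)^\epsilon\rceil$; then $D_N<p$ for large $p$.

\no{9}
We turn to general linear groups, with $p>3$. A dominant weight $\lambda$ of
$GL_m$ will be written as $l=(l_1>\dots>l_m)$, where $l_i=\lambda_i+m-i$. The
$l_i$ are its \emph{beads}. A bead $pj+r$ with $0\le r<p$ has \emph{level} $j$
and lies on \emph{runner} $r$. We picture the runners from left to right.
Write $\Delta(l)$, $\chi(l)$ and $T(l)$ for the Weyl module, its character and
the indecomposable tilting module.

The \emph{class} of $l$ consists of the sum of its beads and the multiset of
their runners. By the linkage principle, modules decompose according to
classes. Let $V$ be the natural module, with basis $e_i$ of weights
$\varepsilon_i$. The functor $-\otimes V$ is the sum of translation functors
$F_r$, with
\[
F_r\chi(l)=\sum_{l_i\equiv r\bmod p}\chi(l+\varepsilon_i), \tag{a}
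\]
where a term with two equal beads is $0$. The adjoint functor $E_r$ moves a
bead from runner $r+1$ to runner $r$.

Translation from a facet to a facet containing it in its closure preserves
indecomposability of tilting modules \cite[II.E.11]{Ja}. So does truncation to
a standard Levi subgroup $L$, that is, taking the weights congruent to the
highest one modulo the roots of $L$ \cite[1.5]{Do}.

We lift tilting modules to $\Z_p$ and give them perfect symmetric
contravariant forms. The $e_i$ are orthonormal, and $F_rT$ inherits a perfect
form from $T$. The norm of a vector $v$ is $\langle v,v\rangle$. We use two
standard facts.

(b) The multiplicity of $T(l)$ as a summand of $T$ is the rank modulo $p$ of
the form on the lattice of highest weight vectors of weight $l$ in $T$.

(c) Let $v$ be a highest weight vector of weight $l$ over $\Q_p$, and let
$l+\varepsilon_i$ be dominant. There is a unique highest weight vector
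$v'=v\otimes e_i+\sum_{j<i}v_j\otimes e_j$ with the $v_j$ in the module
generated by $v$. It satisfies
\[
\langle v',v'\rangle=c_i(l)\langle v,v\rangle,\qquad
c_i(l)=\prod_{j<i}\frac{l_j-l_i}{l_j-l_i-1}.
\]
(This is a classical Wigner coefficient. One reduces to $i=m$, where it equals
$\dim\Delta(l)/\dim\Delta(l+\varepsilon_m)$.)

Suppose that $v$ generates $\Delta(l)$ over $\Z_p$ and that (a) has the single
term $\chi(l+\varepsilon_i)$. The usual Weyl filtration of
$\Delta(l)\otimes V$ shows that $F_r\Delta(l)$ is generated by the projection
of $v\otimes e_i$. This projection is $v'/c_i(l)$. Hence
\[
\text{the generator of $F_r\Delta(l)$ has norm }\langle v,v\rangle/c_i(l).
\tag{d}
\]

\begin{stat}{Lemma 10}
{\rm(a)} Let $2\le m<p$ and let $r<r'$ be runners. There is an indecomposable
tilting $GL_m$-module $P_m$ with $m$ Weyl factors. Their beads have levels
$0,\dots,m-1$, with any one bead on runner $r$ and the others on runner $r'$.

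{\rm(b)} Let $1\le a\le p-2$ and fix three distinct runners. Let $[i,j,k]$ be
the weight whose beads on these runners, from left to right, have levels
$i,j,k$. There is an indecomposable tilting $GL_3$-module $W_a$ with Weyl
factors
\[
[a+2,0,0],\qquad[1,0,a+1],\qquad[a+1,1,0],\qquad[1,1,a].
\]
\end{stat}

For (a), apply $E_r\cdots E_{r'-1}$ to the Steinberg module twisted by a power
of the determinant.

Characters such as those in (b) were studied by Jensen and Parker
\cite{Je,Pa}; we give a direct proof. Put
\[
u_k=\chi(pk+1,1,0)+\chi(pk-p+1,p,1),
\]
omitting the second term when $k=1$. We show that $u_k$ is a tilting character
for $1\le k<p$. For $k=1$ it is the character of $\operatorname{Sym}^{p-1}V$.
By 9(a),
\begin{align*}
F_{p-1}\cdots F_1u_k&=\chi(pk+p,1,0)+\chi(pk+1,p,0)+\chi(pk,p,1),\\
F_0F_{p-1}\cdots F_1u_k&=u_{k+1}+E_0\chi(pk+1,p+1,1).
\end{align*}
In each line the last term is omitted when $k=1$.

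Let $2\le k\le p-2$. Then $\Delta(pk+1,p+1,1)$ is simple by Steinberg's
theorem, so $E_0$ takes it to $T(pk+1,p+1,0)$. The only Weyl factor in the
second line above $(pk+1,p+1,0)$ is $(pk+p+1,1,0)$. The truncation of
$T(pk+p+1,1,0)$ to $GL_2$ is the simple Weyl module $\Delta(pk+p+1,1)$. So
$T(pk+p+1,1,0)$ has no Weyl factor $(pk+1,p+1,0)$. Hence $T(pk+1,p+1,0)$
splits off, and $u_{k+1}$ is a tilting character.

For $2\le k<p$ the module $\operatorname{Sym}^{pk-1}V$ is not simple, so $u_k$
is the character of $T(pk+1,1,0)$. Take $k=a+1$, apply $F_1$, and tensor with
$\det^{p-2}$. This gives (b) for the runners $0,p-2,p-1$. Any other three
runners are reached by translation within an alcove.

\medskip
Let $T$ be $P_m$ or $W_a$. Its \emph{strands} are the three beads of $W_a$,
the two beads of $P_2$, or the left bead of $P_m$ for $m>2$. Using the functors
$F_r$ with $r<p-1$, first move strands to empty runners in any way. Then
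\emph{gather} the beads: move them one at a time, nearest first, to the
rightmost occupied runner.

All Weyl factors of $P_m$ survive this process. Of those of $W_a$, only
$[1,0,a+1]$ and $[a+1,1,0]$ survive. In each case the survivors reach the same
weight. Let $H(T)$ be that weight space in the resulting module. Its form is
perfect. Iterating 9(c) gives an orthogonal basis of $H(T)\otimes\Q_p$,
indexed by the survivors. For a strand $u$, let $Z_u$ be the operator which
multiplies each basis vector by $p$ times the level of $u$ in the
corresponding Weyl factor.

\begin{stat}{Lemma 11}
The $Z_u$ preserve $H(T)$ and are nilpotent modulo $p$. Moreover:

{\rm(a)} $H(P_m)/p\cong\F_p[t]/(t^m)$, with $Z_{\rm left}=t$. If $m=2$, then
$Z_{\rm right}=-t$.

{\rm(b)} $H(W_a)/p\cong\F_p[t]/(t^2)$, with $Z_{\rm left}=at$ and
$Z_{\rm right}=-(a+1)t$.
\end{stat}

Consider the module just before the last move. Its highest weight $l$ has
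multiplicity one. In case (a), $l$ has its left bead at level $0$. In case
(b), $l$ comes from $[1,0,a+1]$. So the last move raises $l_i$, where $i=m$ in
case (a) and $i=2$ in case (b).

The submodule $\Delta(l)$ is saturated and its generator has unit norm. Since
$F_r$ is exact, 9(d) gives a primitive vector of $H(T)$ whose norm has
valuation $i-1$. Let $\pi$ be the orthogonal projection onto its line. As the
form is perfect, $p^{i-1}\pi$ preserves $H(T)$ and is nonzero modulo $p$.

In case (b) put $t=-p\pi$. The result follows from
\[
t^2=-pt,\quad Z_{\rm left}=p(a+1)+at,\quad Z_{\rm middle}=p+t,\quad
Z_{\rm right}=-(a+1)t.
\]
In case (a), the Casimir operator on $P_m$ induces a scalar minus
$2(r'-r)Z_{\rm left}$ on $H(T)$. So $Z_{\rm left}$ preserves $H(T)$. Its
eigenvalues are $0,p,\dots,(m-1)p$, and
\[
\textstyle\prod_{j=1}^{m-1}(Z_{\rm left}-pj)=\pm(m-1)!\,p^{m-1}\pi.
\]
Hence $Z_{\rm left}^m\equiv0$ and $Z_{\rm left}^{m-1}\not\equiv0$ modulo $p$.
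For $m=2$ we have $Z_{\rm right}=p-Z_{\rm left}$. The lemma is proved.

\no{12}
Let $f=f_1+\dots+f_s$ be a sum of $s\ge2$ nonconstant monomials in
$q_1,\dots,q_e$, each with coefficient $1$; repetitions are allowed. Let
$a_1,\dots,a_e\in[1,p-2]$. We define a standard Levi subgroup $L$ of some
$GL_n$, and call its factors \emph{clusters}. In order, they are
\[
\mathsf A,\ \mathsf B_1,\dots,\mathsf B_s,\ \mathsf C_s,\mathsf D_s,\
\mathsf C_{s-1},\mathsf D_{s-1},\ \dots,\ \mathsf C_1,\mathsf D_1,\ \mathsf E.
\]
The clusters $\mathsf A,\mathsf B_i,\mathsf D_i$ carry $P_2$, and $\mathsf E$
carries $P_s$. The symbol $\mathsf C_i$ stands for a row of clusters, one
carrying $W_{a_j}$ for each factor $q_j$ of $f_i$. Thus
\[
n=2+5s+3\textstyle\sum_i\deg f_i. \tag{a}
\]

Put the $s-1$ right beads of $\mathsf E$ on a distant runner $R$. They never
move, and we do not count them as strands. Put all the other beads on the
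runners $0,1,2,\dots$, cluster after cluster. Twist each cluster by a power of
$\det^p$, with exponent affine in $(a_j)$, so that every level occurring in a
cluster exceeds every level occurring in the next. This does not change the
$Z_u$ modulo $p$. The outer tensor product is an indecomposable tilting
$L$-module $T^L_0$. Its highest weight $\lambda$, obtained by listing all the
beads, is dominant for $GL_n$.

A \emph{meeting} of a strand $u$ with its right neighbour $v$ is the following
sequence of moves. Shift all strands to the right of $v$ by one runner,
rightmost first. Move $u$ until it reaches the runner of $v$. Then move one of
the two a step further. The meeting is a \emph{crossing} if $u$ moves on, and
a \emph{bounce} if $v$ does.

A cluster \emph{overtakes} its right neighbour when each of its strands
crosses each strand of the neighbour once. Two neighbouring clusters
\emph{bounce} when their adjacent strands do. We carry out the following
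schedule.
\begin{enumerate}
\item For each $i$, consecutive clusters in the row
$\mathsf C_i,\mathsf D_i$ bounce.
\item For $i=1,\dots,s$ in turn, $\mathsf D_i$ overtakes the
$\mathsf C_j,\mathsf D_j$ with $j<i$ and then bounces with $\mathsf E$.
\item For $i=1,\dots,s$ in turn, $\mathsf B_i$ bounces with $\mathsf A$,
overtakes the $\mathsf B_j,\mathsf C_j$ with $j>i$, and bounces with the first
cluster of $\mathsf C_i$.
\item The beads of each cluster are gathered.
\end{enumerate}
By inspection:

(b) \emph{Only strands of different clusters meet, and no two strands meet
twice.}

In particular, at each meeting the left strand belongs to the earlier cluster
in the original order. Choose $R\ge n$ beyond all runners used in steps
(1)--(3), and assume $p>R+1$.

Let the $j$-th move of the schedule take a bead of cluster $c_j$ from runner
$r_j$ to runner $r_j+1$, for $1\le j\le\tau$. These data depend only on $f$.
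Put $T_0=T(\lambda)$ and $T_j=F_{r_j}T_{j-1}$. Define $T^L_j$ by applying the
functor $F_{r_j}$ of the cluster $c_j$ to $T^L_{j-1}$. Let $\mu$ be the
highest weight of $T^L_\tau$. Its weight space $H^L$ is the tensor product of
the lattices of Lemma 11.

An \emph{$L$-class} consists of a class for each cluster. Let $\sigma_j$ be
the $L$-class of $T^L_j$. A sequence of $L$-classes
$\sigma'_0,\sigma'_1,\dots$ is \emph{admissible} if $\sigma'_0$ contains a
weight $\le\lambda$, and each $\sigma'_j$ is obtained from $\sigma'_{j-1}$ by
moving a bead of some cluster from runner $r_j$ to runner $r_j+1$.

\begin{stat}{Lemma 13}
The only admissible sequence $(\sigma'_j)_{0\le j\le\tau}$ with
$\sigma'_\tau=\sigma_\tau$ is $(\sigma_j)$.
\end{stat}

Undo the moves, starting from the end. A choice arises only at a meeting,
where either of the two strands may be moved back to the left. So it is enough
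to follow the order of the strands.

Number the strands by their initial positions. Let the permutation $x_i$ list
them from left to right after the $i$-th meeting of the schedule, so that
$x_0=1$. Let $s_i$ be the simple transposition of the two positions involved.
By 12(b), $x_{i-1}=\min(x_i,x_is_i)$ in the Bruhat order. A different
admissible sequence gives a different sequence $(x'_i)$ with the same last
term and with $x'_{i-1}\in\{x'_i,x'_is_i\}$.

Let $i_0$ be the last index with $x'_{i_0}\ne x_{i_0}$. For each $i\le i_0$ we
construct $z_i\le x'_i$ which covers $x_i$, and which is obtained from $x_i$
by exchanging two strands that meet after the $i$-th meeting. Start with
$z_{i_0}=x'_{i_0}=x_{i_0}s_{i_0+1}$. Given $z_i$, the lifting property of the
Bruhat order gives $\min(z_i,z_is_i)\le x'_{i-1}$. There are two cases.
\begin{itemize}
\item Suppose $z_is_i>z_i$. Take $z_{i-1}=z_i$ if the $i$-th meeting is a
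bounce, and $z_{i-1}=x_i$ if it is a crossing.
\item Suppose $z_is_i<z_i$. If the meeting were a bounce, the lifting property
would give $z_i=x_is_i$, and its two strands would meet twice. So it is a
crossing, and we take $z_{i-1}=z_is_i$.
\end{itemize}

Now $z_0\le x'_0$ is a simple transposition exchanging strands of different
clusters. So $x'_0$ does not preserve the clusters. Hence, for some $c$, the
first $c$ clusters do not occupy the leftmost runners in $\sigma'_0$. Their
total displacement is then smaller than in the schedule. As they end with the
same sum of beads, they start with a larger sum than in $\lambda$. This is
impossible for a weight $\le\lambda$.

\begin{stat}{Lemma 14}
The multiplicity of $T(\mu)$ in $T_\tau$ is the rank on $H^L/p$ of
$\prod(Z_u-Z_v)$. The product is over all bounces, $u$ being the left strand
and $v$ the right one.
\end{stat}

Write $V=\bigoplus V_c$ according to clusters. Let $H$ be the lattice of
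highest weight vectors of weight $\mu$ in $T_\tau$. Consider the
$L$-equivariant projection
\[
\phi:T_0\otimes V^{\otimes\tau}\longrightarrow
T^L_0\otimes V_{c_1}\otimes\dots\otimes V_{c_\tau}.
\]
We show that it maps $H$ isomorphically onto $H^L$.

First work modulo $p$. Let $U$ be the unipotent radical of the upper
triangular parabolic subgroup with Levi factor $L$. The flag
$\bigoplus_{c'\le c}V_{c'}$ gives a filtration of $(T_{j-1}\otimes V)^U$ whose
subquotients embed in the $T_{j-1}^U\otimes V_c$. An $L$-highest weight vector
in $T_j^U$ is highest for $GL_n$. So every $L$-class occurring in $T_j^U$ has
the same total multiset of runners as $T_j$. By induction, every such
$L$-class is the $j$-th term of an admissible sequence.

By Lemma 13, the only contribution to the $\sigma_j$-component of $T_j^U$
comes from $(T_{j-1}^U)_{\sigma_{j-1}}\otimes V_{c_j}$. So the projection
$V\to V_{c_j}$ induces an injection
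\[
(T_j^U)_{\sigma_j}\longrightarrow
\bigl((T_{j-1}^U)_{\sigma_{j-1}}\otimes V_{c_j}\bigr)_{\sigma_j}.
\]
Also $(T_0^U)_{\sigma_0}=T^L_0$, by truncation. Hence $\phi$ embeds $H/p$ in
$H^L/p$.

Now work over $\Q_p$. Take the highest weight vector of a surviving Weyl
factor of $T^L_0$. It is also highest for $GL_n$. By our choice of levels, its
weight stays dominant for $GL_n$ throughout the schedule. Iterating 9(c) for
$GL_n$ gives a vector $w\in H\otimes\Q_p$. Iterating it for $L$ gives a vector
$w^L\in H^L\otimes\Q_p$. The uniqueness in 9(c) shows that $\phi(w)=w^L$.

The $w^L$ form a basis, and the rank of $H$ is at most that of $H^L$. So the
$w$ form a basis too, and $\phi(H)\subset H^L$. Being injective modulo $p$,
the map $\phi:H\to H^L$ is an isomorphism. Both bases are orthogonal, since
their members come from nonisomorphic Weyl factors.

By 9(c),
\[
\frac{\langle w,w\rangle}{\langle w^L,w^L\rangle}
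=\prod_{j=1}^\tau\ \prod_{b'}\frac{b'-b}{b'-b-1}.
\]
Here $b$ is the bead about to make the $j$-th move, and $b'$ runs over the
beads of the clusters earlier than $c_j$. Each numerator and denominator is
the eigenvalue on $w^L$ of an operator $Z_u-Z_v+\kappa$, where $\kappa$ is an
integer with $|\kappa|\le R+1$. This operator is invertible on $H^L$ unless
$\kappa=0$.

No bead moves onto a runner containing a bead of an earlier cluster, so
$\kappa\ne0$ in every denominator. A bead leaves such a runner exactly at the
last move of a bounce. Hence the form on $H$ corresponds to the perfect form
on $H^L$ composed with $\prod(Z_u-Z_v)$ and with an invertible operator. The
lemma follows from 9(b).

\begin{stat}{Theorem 15}
Let $f\in\N[q_1,\dots,q_e]$ be nonzero. There are integers $n$ and $R$, a word
$\Theta=F_{r_\tau}\cdots F_{r_1}$, vectors $\lambda'',\mu''\in\Z^n$ and affine
maps $\lambda',\mu':\Z^e\to\Z^n$ with the following property. Let $p>R+1$ and
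$a\in[1,p-2]^e$. Put $\lambda=p\lambda'(a)+\lambda''$ and
$\mu=p\mu'(a)+\mu''$. Then the multiplicity of $T(\mu)$ in the $GL_n$-module
$\Theta T(\lambda)$ is
\[
\begin{cases}
0&\text{if }f(1+a_1^{-1},\dots,1+a_e^{-1})=0\text{ in }\F_p,\\
1&\text{otherwise.}
\end{cases}
\]
The corresponding multiplicity for the quantum group is always $1$. In the
first case $S_\eta\ne S^1_\eta$ for some $\eta\in X^{++}$ of $SL_n$ with
$|\eta|\le C_f\,p\max_ja_j$, where $C_f$ depends only on $f$.
\end{stat}

Replacing $f$ by $2q_1f$ if necessary, we may use no.~12. By Lemma 11,
$H^L/p$ is the algebra generated by one variable $t_c$ for each cluster, with
$t_{\mathsf E}^s=0$ and $t_c^2=0$ for $c\ne\mathsf E$. A bounce of $c$ with
its right neighbour $c'$ contributes the factor
$-(\beta_ct_c+\alpha_{c'}t_{c'})$ in Lemma 14. Here
$(\alpha_c,\beta_c)=(a_j,a_j+1)$ if $c$ carries $W_{a_j}$, and
$(\alpha_c,\beta_c)=(1,1)$ otherwise.

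The bounces are the edges of the $s$ chains
$\mathsf A,\mathsf B_i,\mathsf C_i,\mathsf D_i,\mathsf E$, which have only
their ends in common. The number of edges equals the top degree of the
algebra. So the product is a multiple of the top monomial. Its rank is $1$ if
the coefficient is nonzero, and $0$ otherwise.

In the product along the $i$-th chain, the part divisible by all its inner
variables is
\[
\pm\Bigl(t_{\mathsf A}\prod_c\beta_c+t_{\mathsf E}\prod_c\alpha_c\Bigr)
\prod_ct_c,
\]
where $c$ runs over the inner clusters of the chain. The $\alpha_c$ are units,
and $\prod_c\beta_c/\alpha_c=f_i(q)$ with $q_j=1+a_j^{-1}$. The coefficient of
$t_{\mathsf A}t_{\mathsf E}^{s-1}$ in
$\prod_i(f_i(q)t_{\mathsf A}+t_{\mathsf E})$ is $f(q)$. This proves the first
assertion.

Next fix $a$, vary $p$, and describe weights by the levels and runners of
their beads. The rule 9(a) for the $F_{r_j}$ is independent of $p$. So are the
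quantum tilting multiplicities, which depend only on the facets involved
\cite{S1,S2}. Hence the quantum multiplicity in the theorem is independent of
$p$. For $p$ large in terms of $a$, it equals the modular one by Theorem 7.
The latter is then $1$, since $f(q)$ is a positive rational number.

Finally, suppose that $S_\eta=S^1_\eta$ whenever
$|\eta|\le\lambda_1-\lambda_n+\tau$. The modular and quantum multiplicities
are then computed from the same characters, so they agree. This proves the
last assertion.

\begin{stat}{Corollary 16}
Let $d\ge1$ and $G=SL_{48d+42}$. For every large $p$ there is
$\eta\in X^{++}$ with $|\eta|\le C_d\,p^{1+1/(2d-1)}$ and
$S_\eta\ne S^1_\eta$. For this $\eta$, formula {\rm1(a)} fails for all $k$ and
all $\z^0,\dots,\z^{k-1}$.
\end{stat}

Put $y=\frac12p^{1/(2d-1)}$. Let $\mathcal B$ be the set of numbers
$\prod_{j=1}^d(1+1/a_j)$, where the $a_j$ are distinct primes in $(2y/3,y]$.
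For large $p$, no $a_i$ divides an $a_j+1$. So the product has denominator
$v=\prod a_j$ in lowest terms. Hence $\mathcal B$ has at least a constant
times $(y/\log y)^d$ elements.

Write an element of $\mathcal B$ as $1+u/v$, with $0<u<2^dy^{d-1}$ and
$v\le y^d$. For two elements we have $|uv'-u'v|<2^dy^{2d-1}\le p$. So
$\mathcal B$ maps injectively to $\F_p$. Moreover $|\mathcal B|^2>2p$ for
large $p$.

Glibichuk and Rudnev \cite{GR} proved that if $\mathcal B\subset\F_p$ and
$|\mathcal B|^2\ge2p$, then every element of $\F_p$ is a sum of eight products
$bb'$ with $b,b'\in\mathcal B$. So the polynomial
\[
f=\sum_{i=1}^8\prod_{j=1}^{2d}q_{ij}
\]
vanishes modulo $p$ at a point $q_{ij}=1+1/a_{ij}$ with all $a_{ij}\le y$. By
12(a) the corresponding $n$ is $48d+42$. Now apply Theorem 15 and 3(a).

\no{17}
By Corollary 16, for $SL_{48d+42}$ any integer $D_N$ as in Theorem 7 is
divisible by all large primes up to a constant times $N^{2d-1}$. So $\log D_N$
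is at least a constant times $N^{2d-1}$. Thus the best exponent $C$ in
Theorem 7 grows at least linearly with the rank along this family. The
exponent given by the proof of Theorem 7 is much larger. I have not determined
the best one, and I do not know whether the exceptional primes in Corollary
8(a) can be removed.

As $a$ runs over $[1,p-2]$, the element $1+a^{-1}$ runs over
$\F_p\setminus\{0,1\}$. An extra variable specialized to $-1$ allows
polynomials with coefficients of either sign. So Theorem 15 shows that, for
any affine hypersurface over $\Z$, the tilting characters of one fixed $SL_n$
detect its $\F_p$-points with coordinates different from $0$ and $1$, for all
large $p$. Any formula for all the $S_\z$ with $p\gg0$ has to contain this
information.

\begin{thebibliography}{AMRW}
\bibitem[AHR]{AHR} P. Achar, W. Hardesty and S. Riche, On the Humphreys
conjecture on support varieties of tilting modules, Transform. Groups 24
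(2019).
\bibitem[AMRW]{AMRW} P. Achar, S. Makisumi, S. Riche and G. Williamson, Koszul
duality for Kac--Moody groups and characters of tilting modules, J. Amer.
Math. Soc. 32 (2019).
\bibitem[AR]{AR} P. Achar and S. Riche, Reductive groups, the loop
Grassmannian, and the Springer resolution, Invent. Math. 214 (2018).
\bibitem[A1]{A1} H. H. Andersen, Tensor products of quantized tilting modules,
Comm. Math. Phys. 149 (1992).
\bibitem[A2]{A2} H. H. Andersen, Filtrations and tilting modules, Ann. Sci.
\'Ecole Norm. Sup. 30 (1997).
\bibitem[AB]{AB} D. Arinkin and R. Bezrukavnikov, Perverse coherent sheaves,
Mosc. Math. J. 10 (2010).
\bibitem[As]{As} M. Aschenbrenner, Ideal membership in polynomial rings over
the integers, J. Amer. Math. Soc. 17 (2004).
\bibitem[B1]{B1} R. Bezrukavnikov, Cohomology of tilting modules over quantum
groups and t-structures on derived categories of coherent sheaves, Invent.
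Math. 166 (2006).
\bibitem[B2]{B2} R. Bezrukavnikov, Noncommutative counterparts of the Springer
resolution, Proc. ICM 2006, arXiv:math/0604445.
\bibitem[BM]{BM} R. Bezrukavnikov and I. Mirkovi\'c, Representations of
semisimple Lie algebras in prime characteristic and the noncommutative
Springer resolution, Ann. of Math. 178 (2013).
\bibitem[Do]{Do} S. Donkin, On tilting modules for algebraic groups, Math. Z.
212 (1993).
\bibitem[EH]{EH} B. Elias and A. Hazi, Matrix recursion for exotic
realizations, arXiv:2612.14064.
\bibitem[Fi]{Fi} P. Fiebig, An upper bound on the exceptional characteristics
for Lusztig's character formula, J. Reine Angew. Math. 673 (2012).
\bibitem[GR]{GR} A. Glibichuk and M. Rudnev, On additive properties of product
sets in an arbitrary finite field, J. Anal. Math. 108 (2009).
\bibitem[Ja]{Ja} J. C. Jantzen, Representations of algebraic groups, 2nd ed.,
Amer. Math. Soc., 2003.
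\bibitem[Je]{Je} J. G. Jensen, On the character of some modular indecomposable
tilting modules for $SL_3$, J. Algebra 232 (2000).
\bibitem[LW]{LW} G. Lusztig and G. Williamson, On the character of certain
tilting modules, arXiv:1502.04904.
\bibitem[LW2]{LW2} G. Lusztig and G. Williamson, Billiards and tilting
characters for $SL_3$, SIGMA 14 (2018), 015.
\bibitem[Pa]{Pa} A. Parker, Some remarks on a result of Jensen and tilting
modules for $SL_3(k)$ and $q$-$GL_3(k)$, arXiv:0809.2249.
\bibitem[RW]{RW} S. Riche and G. Williamson, Tilting modules and the
$p$-canonical basis, Ast\'erisque 397 (2018).
\bibitem[S1]{S1} W. Soergel, Kazhdan--Lusztig polynomials and a combinatoric
for tilting modules, Represent. Theory 1 (1997).
\bibitem[S2]{S2} W. Soergel, Character formulas for tilting modules over
Kac--Moody algebras, Represent. Theory 2 (1998).
\bibitem[W]{W} G. Williamson, Schubert calculus and torsion explosion, J.
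Amer. Math. Soc. 30 (2017).
\end{thebibliography}
\end{document}
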